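\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,titlesec}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\qq}{\mathbf{q}}
\renewcommand{\aa}{\mathbf{a}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\titleformat{\section}{\normalfont\scshape\centering}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{0.5em}{}[.]

\begin{document}
\title{\textbf{The optimal $A_2$ exponent for rough singular integrals with scalar and matrix weights}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
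\noindent
We use almost orthogonality between the generations of a sparse family to prove that a homogeneous singular integral with bounded angular part has norm at most $C[W]_{A_2}^{3/2}\log^{3/2}(e+[W]_{A_2})$ on the matrix-weighted space $L^2_W$. The best exponents previously known to us were $5/2$ for matrix weights and $2$ for scalar weights. We also construct one such operator for which the exponent $3/2$ cannot be lowered, even for scalar weights. Thus the linear $A_2$ bound fails for rough singular integrals, and the optimal exponent is $3/2$ for matrices of every size. As an application, we show that the optimal exponent for commutators of order $k$ is $k+3/2$.
\end{abstract}

\section{Introduction}

Let $d\geq 2$ and let $\Omega\in L^\infty(S^{d-1})$ have integral zero. The \emph{rough singular integral} associated with $\Omega$ is
\[
T_\Omega f(x)=\mathrm{p.v.}\int_{\R^d}\frac{\Omega(y/|y|)}{|y|^d}\,f(x-y)\,dy .
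\]
It acts on $\C^m$-valued functions coordinatewise. A \emph{matrix weight} is a function $W$ on $\R^d$ whose values are positive definite $m\times m$ matrices, with $W$ and $W^{-1}$ locally integrable. The space $L^2_W$ has norm $\|W^{1/2}f\|_{L^2}$. Writing $\av{\cdot}_I$ for the average over a cube $I$, we say that $W$ is an $A_2$-weight if
\[
[W]_{A_2}:=\sup_I\big\|\av{W}_I^{1/2}\av{W^{-1}}_I^{1/2}\big\|^2<\infty .
\]
Each nonzero $e\in\C^m$ gives a scalar weight $w_e=(We\,|\,e)$. With $\mathcal M$ denoting the Hardy--Littlewood maximal operator, we put
\[
[W]_{A_\infty}:=\sup_{e\neq0}\ \sup_I\frac{1}{w_e(I)}\int_I \mathcal M(1_Iw_e).
\]
It is known that $1\le [W^{\pm1}]_{A_\infty}\le C_d[W]_{A_2}$, see \cite{HP13,NPTV17}.

For smooth kernels, the dependence of the operator norm on the weight is understood. A Calder\'on--Zygmund operator $T$ obeys a linear bound in $[w]_{A_2}$ for scalar weights \cite{Hyt12}. For matrix weights, Nazarov, Petermichl, Treil and Volberg \cite{NPTV17} proved that
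\begin{equation}\label{NPTV}
\|T\|_{L^2_W\to L^2_W}\le C_{d,m,T}\,[W]_{A_2}^{1/2}[W]_{A_\infty}^{1/2}[W^{-1}]_{A_\infty}^{1/2},
\end{equation}
where the constant depends on $T$ through its $L^2$-norm and its kernel bounds. The resulting exponent $3/2$ is sharp for the Hilbert transform \cite{DPTV24}, and for all non-degenerate convolution Calder\'on--Zygmund operators \cite{BYY26}.

Less is known for rough kernels. Boundedness of $T_\Omega$ for scalar $A_2$-weights goes back to Duoandikoetxea and Rubio de Francia \cite{DR86}. Hyt\"onen, Roncal and Tapiola \cite{HRT17} obtained the bound $C[w]_{A_2}^2$ and raised the question of whether the linear bound holds. The sparse domination theorem of \cite{CCDO17} and the mixed estimates of \cite{LPRR19} again give the exponent $2$, and Lerner \cite{Ler18} showed that $2$ is sharp for the composition $\mathcal M\circ T_\Omega$. For matrix weights, Di Plinio, Hyt\"onen and Li \cite{DHL20} obtained the exponent $5/2$; see also \cite{MR22}. In both settings the known estimates pay one full power of the characteristic for the lack of smoothness.

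Our purpose is to find the correct exponent. We start from an idea of Limani and Pott \cite{LP21}, which has a precursor in the work of Katz and Pereyra \cite{KP99}. They split a sparse operator into generations and show that the generations are almost orthogonal in $L^2_W$. The reason is that each scalar weight $w_e$ loses a definite portion of its mass in passing from one generation to the next. If the $A_\infty$-characteristics are of size $\aa$, then only about $\aa$ consecutive generations interact, which explains \eqref{NPTV}.

This mechanism becomes stronger when each step skips $M$ generations, since then only about $\aa/M$ steps interact. On the other hand, the part of $T_\Omega$ which oscillates about $M$ dyadic scales below the size of its kernel costs a factor $M$ in the usual sparse bounds. We show that this part is felt only where the test functions pass through many generations in quick succession. The two factors $M$ then cancel, and roughness costs no more than a logarithm.

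\section{Main results and outline}

Throughout, we abbreviate
\[
\qq=[W]_{A_2},\qquad \aa=\max\big\{[W]_{A_\infty},[W^{-1}]_{A_\infty}\big\}.
\]

\begin{thm}\label{upper}
Let $d\ge2$ and $m\ge1$. For every $\Omega\in L^\infty(S^{d-1})$ with integral zero and every $m\times m$ matrix $A_2$-weight $W$,
\[
\|T_\Omega\|_{L^2_W\to L^2_W}\le C_{d,m}\,\|\Omega\|_\infty\,\qq^{1/2}\,\aa\,\log^{3/2}(e+\aa).
\]
In particular, the norm is at most $C_{d,m}\|\Omega\|_\infty[W]_{A_2}^{3/2}\log^{3/2}(e+[W]_{A_2})$.
\end{thm}

The power $3/2$ is already needed for scalar weights, and for a single kernel.

\begin{thm}\label{lower}
For every $d\ge2$ there is a function $\Omega$ with integral zero and $\|\Omega\|_\infty\le1$ which has the following property. For each integer $L\ge2$ there is a scalar weight $w$ with
\[
[w]_{A_2}\le C_dL\qquad\text{and}\qquad\|T_\Omega\|_{L^2_w\to L^2_w}\ge c_dL^{3/2}.
\]
\end{thm}

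Taking scalar multiples of the identity matrix as weights, we obtain the answer to the question above.

\begin{cor}\label{exponent}
For all $d\ge2$ and $m\ge1$, the infimum of those $\alpha$ for which $\|T_\Omega\|_{L^2_W\to L^2_W}\le C_{d,m,\alpha}\|\Omega\|_\infty[W]_{A_2}^\alpha$ holds for all $\Omega$ and $W$ is $3/2$.
\end{cor}

Thus the gap between scalar and matrix weights, which is half a power for smooth kernels, disappears for rough ones. For matrix weights, the lower bound for the exponent also follows from \cite{BYY26}, so the new point there is Theorem \ref{upper}. For scalar weights, we know of no earlier upper bound with exponent below $2$, nor of an earlier lower bound with exponent above $1$. We have not decided whether the logarithm in Theorem \ref{upper} can be removed, and we make no claim about the optimal exponent on $L^p$ for $p\ne2$.

For a real function $b\in BMO(\R^d)$, let $T_\Omega^{b,0}=T_\Omega$ and $T_\Omega^{b,k}=[b,T_\Omega^{b,k-1}]$. For scalar weights, \cite{HRT17} and \cite{CPP12} together give the exponent $k+2$ for these operators. Our results yield the optimal one.

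\begin{thm}\label{comm}
Let $k\ge1$. Under the assumptions of Theorem \ref{upper},
\[
\|T_\Omega^{b,k}\|_{L^2_W\to L^2_W}\le C_{d,m,k}\|\Omega\|_\infty\|b\|_{BMO}^k\,[W]_{A_2}^{k+3/2}\log^{3/2}(e+[W]_{A_2}).
\]
There is one pair $\Omega,b$ for which the exponent $k+3/2$ cannot be lowered, even for scalar weights.
\end{thm}

Section \ref{prelim} reduces $T_\Omega$ to a dyadic model, constructs the stopping cubes and proves the orthogonality estimates. Theorems \ref{lower} and \ref{upper} are proved in Section \ref{proofs}, and Theorem \ref{comm} in Section \ref{commsec}.

\section{Preliminary results and notations}\label{prelim}

We assume $\|\Omega\|_\infty\le1$. The constants in $\lesssim$ depend only on $d$ and $m$. We write $\langle f,g\rangle=\int(f\,|\,g)$, and norms without a weight refer to Lebesgue measure.

\subsection{A dyadic model}
Fix a smooth function $\eta$ supported in $[1/16,1/4]$, with $\sum_{n\in\Z}\eta(2^nr)=1$ for $r>0$, and put
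\[
K_n(x)=\Omega(x/|x|)\,|x|^{-d}\,\eta(2^n|x|).
\]
For $f\in C_c^\infty$, the symmetric partial sums of $\sum_n K_n*f$ converge pointwise to $T_\Omega f$. By Fatou's lemma, density and dilation, it suffices to estimate $\sum_{n=0}^{n_{\max}}K_n*f$ uniformly in $n_{\max}$.

For $\omega\in[0,1)^d$, let $\Dy^\omega_n$ be the standard dyadic cubes of side $2^{-n}$, translated by $\omega$. Only $n\geq0$ will occur. We call $n=n(I)$ the \emph{level} of $I\in\Dy^\omega_n$, and write $\E_n$ for the averaging operator over the cubes of level $n$. Let $\frac12I$ be the cube concentric with $I$ of half its side. It is a union of $2^d$ cubes of level $n+2$. Define
\[
T_Iu=K_n*\big(1_{\frac12I}(u-\E_{n+2}u)\big),\qquad I\in\Dy_n^\omega .
\]
The following averaging over central positions is a variant of the one in \cite{GH18}. Shifting $\omega$ by $2^{-n-2}z$, with $z\in\{0,1,2,3\}^d$, leaves $\Dy^\omega_{n+2}$ unchanged. Each cube of that partition lies in some $\frac12I$, $I\in\Dy_n^\omega$, for exactly $2^d$ of these $4^d$ shifts. Moreover, the mean of $\E_ju$ over $\omega$ is $\Phi_j*u$, where $\Phi_j(x)=2^{jd}\prod_i(1-2^j|x_i|)_+$. Consequently
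\begin{equation}\label{repr}
K_n*u=K_n*\Phi_{n+2}*u+2^d\int_{[0,1)^d}\sum_{I\in\Dy_n^\omega}T_Iu\,d\omega .
\end{equation}
The functions $K_n*\Phi_{n+2}$ are the $L^1$-normalized dilates of one compactly supported Lipschitz function with integral zero. Their partial sums therefore define Calder\'on--Zygmund operators with uniform constants, and these are covered by \eqref{NPTV}. It remains to treat $\sum_IT_I$ for a fixed $\omega$, which we now drop from the notation. We set $T_I=0$ when $n(I)>n_{\max}$.

The only deep fact about rough kernels that we need is the single-scale case of the two main estimates in Section 2 of Seeger's paper \cite{See96}. For small $s$ one may take $\Gamma_s=0$.

\begin{prop}[Seeger]\label{seeger}
There is $\delta=\delta(d)>0$ such that for each integer $s\ge0$ there is a convolution operator $\Gamma_s$ with the following property. Let $v=\sum_Jv_J$ be a finite sum over disjoint cubes $J$ of side $2^{-s}$, where $v_J$ is supported in $J$, $\int v_J=0$ and $\|v_J\|_1\le\lambda|J|$. Then
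\[
\|\Gamma_sv\|_2^2\lesssim2^{-2\delta s}\lambda\|v\|_1,\qquad\|K_0*v-\Gamma_sv\|_1\lesssim2^{-2\delta s}\|v\|_1 .
\]
\end{prop}

\begin{lemma}\label{model}
Let $n(I)=n$ and $s\ge0$. The kernel of $T_I$ is supported in $I\times I$, is bounded by $C/|I|$, and has integral zero in each variable. Furthermore,
\begin{align}
\|T_I(1-\E_{n+s})u\|_2^2&\lesssim2^{-\delta s}\,\big\|1_I\E_{n+s}|u|\big\|_\infty\|1_Iu\|_1,\label{model1}\\
\|T_I(1-\E_{n+s})\|_{L^2\to L^2}&\lesssim2^{-\delta s/2}.\label{model2}
\end{align}
The same holds for $T_I^*$.
\end{lemma}

\begin{proof}
The statements about the kernel follow from the definition, because $K_n$ is supported in $|x|\le2^{-n}/4$ and has integral zero. Let $u$ be supported in $I$ and put $\lambda=\|\E_{n+s}|u|\|_\infty$. The function $v=u-\E_{n+s}u$ is a sum of the kind in Proposition \ref{seeger}, after rescaling, with $\|v\|_1\le2\lambda|I|$. Since $K_n*v$ is supported in $2I$, the Cauchy--Schwarz inequality gives $\|K_n*v\|_1\lesssim2^{-\delta s}\lambda|I|$.

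For $s\ge2$ we have $T_I(1-\E_{n+s})u=K_n*(1-\E_{n+s})(1_{\frac12I}u)$. Hence
\begin{equation}\label{L1}
\|T_I(1-\E_{n+s})u\|_1\lesssim2^{-\delta s}\lambda|I|,
\end{equation}
and this is trivial for $s<2$. The adjoint is $T_I^*v=(1-\E_{n+2})(1_{\frac12I}\,\widetilde K_n*v)$, where $\widetilde K_n(x)=\overline{K_n(-x)}$ is a kernel of the same type. So \eqref{L1} also holds for $T_I^*$.

The kernel bound gives $\|T_I(1-\E_{n+s})u\|_\infty\lesssim\|u\|_1/|I|$. Multiplying this by \eqref{L1} proves \eqref{model1}. Finally, $T_I(1-\E_{n+s})$ has norm $\lesssim2^{-\delta s}|I|$ from $L^\infty$ to $L^1$, and norm $\lesssim1/|I|$ from $L^1$ to $L^\infty$. The Riesz--Thorin theorem gives \eqref{model2}.
\end{proof}

\subsection{Layers}
Put $\Lambda=2^{d+2}m$, and fix an integer $c_1\geq 1$ with
\begin{equation}\label{c1}
2^{-\delta c_1/2}\Lambda^4\le\tfrac14,\qquad\text{and set}\quad\kappa=4c_1 .
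\end{equation}
As in \cite{HRT17}, we group the oscillations of the kernel into layers of doubling depth. Let $M\in\{1,2,4,\dots\}$ and $N=\kappa M$. For $n(I)=n$, define
\[
U_I=U_I^M=\E_{n+2N}T_I\E_{n+2N}-\E_{n+N}T_I\E_{n+N},
\]
where the second term is omitted if $M=1$. By \eqref{model2} and its adjoint version, $T_I=\sum_MU_I^M$ in operator norm on $L^2$. We write $D_I=1_I(\E_{n+2N}-\E_n)$.

\begin{lemma}\label{layer}
The kernel of $U_I$ is supported in $I\times I$ and bounded by $C/|I|$. We have $U_I=D_IU_ID_I$ and $\|U_I\|_{L^2\to L^2}\lesssim2^{-\delta N/2}$. For $0\le s\le N$,
\begin{equation}\label{Uest}
\|U_Iu\|_2^2\lesssim2^{-\delta s}\,\big\|1_I\E_{n+s}|u|\big\|_\infty\|1_Iu\|_1 .
\end{equation}
The same holds for $U_I^*$.
\end{lemma}

\begin{proof}
The kernel bound and the identity $U_I=D_IU_ID_I$ follow from the first part of Lemma \ref{model}. When $M=1$, the remaining assertions follow from the kernel bound, as $\kappa$ is a constant. Let $M\ge2$. Both terms in $U_I$ are within $C2^{-\delta N/2}$ of $T_I$ in norm, which gives the bound for $\|U_I\|$.

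For \eqref{Uest}, take $u$ supported in $I$ and split $u=\E_{n+s}u+(1-\E_{n+s})u$. For the first part, use the bound for $\|U_I\|$ and $\|\E_{n+s}u\|_2^2\le\|\E_{n+s}|u|\|_\infty\|u\|_1$. For the second, apply \eqref{model1} to $\E_{n+t}u$ with $t=N$ and $t=2N$, noting that $\E_{n+s}|\E_{n+t}u|\le\E_{n+s}|u|$.
\end{proof}

\subsection{The stopping cubes}
Fix bounded, compactly supported $\C^m$-valued functions $f,g$, and normalize them so that
\[
\varphi=|W^{1/2}f|\quad\text{and}\quad\psi=|W^{-1/2}g|\qquad\text{satisfy}\qquad\|\varphi\|_2=\|\psi\|_2=1 .
\]
By a \emph{component} we mean a scalar function $(f\,|\,e)$ or $(g\,|\,e)$ with $e\in\C^m$. We build a family $\Sp$ by a stopping rule of the convex body type used in \cite{NPTV17}. All cubes of level $0$ belong to $\Sp$. The children of $R\in\Sp$ are the maximal dyadic cubes $J\subset R$ such that $\av{|u|}_J>4m\av{|u|}_R$ for some component $u$.

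These children cover at most half of $R$. Indeed, choose an Auerbach basis $u_1,\dots,u_r$, $r\le m$, of the space of components of $f$, viewed as a subspace of $L^1(R,dx/|R|)$. Then every component of $f$ satisfies $|u|\le\av{|u|}_R\sum_i|u_i|$ on $R$. A cube selected because of $f$ therefore has $\av{\sum_i|u_i|}_J>4m$, and such cubes cover at most $|R|/4$. The same applies to $g$.

Let $\pi(I)$ be the smallest cube of $\Sp$ containing $I$. For every component $u$ and every dyadic $J\subset R\in\Sp$, the construction gives
\begin{equation}\label{growth}
\av{|u|}_J\le\Lambda^{j+1}\av{|u|}_R,\qquad j=\#\{R'\in\Sp:J\subset R'\subsetneq R\}.
\end{equation}
We count generations below a dyadic cube $I$ by means of
\[
\nu_I^t(z)=\#\{R\in\Sp:z\in R\subsetneq I,\ n(R)\le t\},\qquad\nu_I=\nu_I^\infty .
\]
Sparseness gives $|\{z\in I:\nu_I(z)\ge j\}|\le2^{1-j}|I|$, and so
\begin{equation}\label{expint}
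\av{2^{\nu_I/2}}_I\lesssim1\qquad\text{for every dyadic cube }I.
\end{equation}
In particular $\nu_I$ is finite almost everywhere. We shall use repeatedly that, as $R$ runs over the cubes of $\Sp$ containing $z$, the numbers $\nu_R(z)$ are distinct.

For a dyadic cube $I$, put $f_I=\av{W^{-1}}_I^{-1/2}f$ and $g_I=\av{W}_I^{-1/2}g$. The $A_2$-condition gives
\begin{equation}\label{A2use}
|(f(y)\,|\,g(x))|\le\qq^{1/2}|f_I(y)|\,|g_I(x)|.
\end{equation}
For $R\in\Sp$, the \emph{$R$-coordinates} are the components $f^i=(f\,|\,\av{W}_R^{1/2}e_i)$ and $g^i=(g\,|\,\av{W}_R^{-1/2}e_i)$, where $e_1,\dots,e_m$ is the standard basis. They satisfy
\begin{equation}\label{coord}
(f(y)\,|\,g(x))=\sum_{i=1}^mf^i(y)\overline{g^i(x)},\qquad|f^i|\le\qq^{1/2}|f_R|,\qquad|g^i|\le|g_R| .
\end{equation}

\subsection{Almost orthogonality of the generations}
The next lemma is the form in which we use the idea of \cite{LP21}: a cube interacts only weakly with what lies many generations below it. We state it as a Schur test, because we shall need multiplicities that vary from point to point. Put $\gamma=2^{-d-3}/\aa$.

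\begin{lemma}\label{decay}
For every dyadic cube $I$ and every function $\chi\ge0$,
\[
\av{\chi|f_I|}_I^2\lesssim\av{\chi^2\varphi^2\,2^{-\gamma\nu_I}}_I,\qquad\av{\chi|g_I|}_I^2\lesssim\av{\chi^2\psi^2\,2^{-\gamma\nu_I}}_I .
\]
\end{lemma}

\begin{proof}
The sharp reverse H\"older inequality \cite{HPR12} states that
\begin{equation}\label{RH}
\av{w^{1+\varepsilon}}_I\le2\av{w}_I^{1+\varepsilon}\qquad\text{whenever}\quad0<\varepsilon\le 2^{-d-1}/[w]_{A_\infty}.
\end{equation}
We have $|g_I|\le v^{1/2}\psi$, where $v=\sum_i(Wa_i\,|\,a_i)$ and $a_i=\av{W}_I^{-1/2}e_i$. Each term of $v$ is a scalar weight $w_{a_i}$ with average $1$ on $I$. Take $\varepsilon=4\gamma$ in \eqref{RH}. Since $\gamma(1+\varepsilon)/\varepsilon\le1/2$, H\"older's inequality and \eqref{expint} give $\av{v\,2^{\gamma\nu_I}}_I\lesssim1$. The second estimate now follows from the Cauchy--Schwarz inequality. The first is the same argument for $W^{-1}$.
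\end{proof}

Taking $\chi=1$ and summing a geometric series at each point, we obtain
\begin{equation}\label{sparse1}
\sum_{R\in\Sp}|R|\av{|f_R|}_R^2\lesssim\aa,\qquad\sum_{R\in\Sp}|R|\av{|g_R|}_R^2\lesssim\aa .
\end{equation}
By \eqref{coord}, with $R$-coordinates in the term indexed by $R$, it follows that
\begin{equation}\label{sparse2}
\sum_{R\in\Sp}\sum_{i=1}^m|R|\av{|f^i|}_R\av{|g^i|}_R\lesssim\qq^{1/2}\aa .
\end{equation}

Now fix a layer $M$, with $N=\kappa M$. From here on, $P$ always denotes a cube whose level is a multiple of $M$. Its \emph{block} is
\[
\B(P)=\{I\subset P:\ n(P)\le n(I)<n(P)+M\},
\]
and the blocks partition the dyadic cubes. The \emph{window} of $P$ is the range of levels $(n(P),n(P)+3N]$. For fixed $z$, each level belongs to the windows of at most $3\kappa$ cubes $P\ni z$. We put
\[
\nu_P^*=\nu_P^{\,n(P)+3N},\qquad H_P=\{z\in P:\nu_P^*(z)>2M\}.
\]
Thus $H_P$ consists of the points which pass through many generations inside the window.

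\begin{lemma}\label{count}
Let $\tau=2^{-\gamma M/4}$. The following hold at almost every point.
\begin{enumerate}
\item[(i)] $\displaystyle\sum_P\nu_P^*\sum_{I\in\B(P)}1_I\,2^{-\gamma\nu_I}\lesssim M(\aa+M)$.
\item[(ii)] If $F_I\subset I\cap H_P$ for $I\in\B(P)$, and $\sum_{I\in\B(P)}1_{F_I}\le k$ for every $P$, then
\[
\sum_P\sum_{I\in\B(P)}1_{F_I}2^{-\gamma\nu_I}\lesssim\frac{k\,\aa\,\tau}{M}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z$. For $P\ni z$, let $\theta_P$ be the maximum of $2^{-\gamma\nu_I(z)/2}$ over the $M$ cubes $I\in\B(P)$ containing $z$. Suppose that $R\in\Sp$ is counted by $\nu_P^*(z)$, and that $z\in I\in\B(P)$. Either $R\subset I$, or $I\subsetneq R$ with $n(I)-n(R)<M$. In both cases $\nu_I(z)\ge\nu_R(z)-M$. Each $R$ is counted for at most $3\kappa$ cubes $P$, so
\begin{equation}\label{theta}
\sum_{P\ni z}\nu_P^*(z)\,\theta_P\le3\kappa\sum_{j\ge0}\min\{1,2^{-\gamma(j-M)/2}\}\lesssim M+\aa .
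\end{equation}
This proves (i).

If $z\in I\cap H_P$, then at most $M-1$ of the cubes counted by $\nu_P^*(z)$ contain $I$, so $\nu_I(z)\ge M$. Hence $2^{-\gamma\nu_I(z)}\le\tau^2\theta_P$. Also $1\le\nu_P^*(z)/M$. By \eqref{theta}, the sum in (ii) is $\lesssim k\tau^2(M+\aa)/M$. Finally, $(M+\aa)\tau\lesssim\aa$.
\end{proof}

\subsection{Orthogonality between two generations}
The error terms will be summed without weights, using the following lemma.

\begin{lemma}\label{orth}
Let $R\in\Sp$, let $u$ be a component and put $\mu=\av{|u|}_R$. Let $Z\subset\{0,1,\dots,h\}$ and $G_P=\{z\in P:\nu_P^*(z)\in Z\}$. Then
\begin{align}
\sum_{\pi(P)=R}\ \sum_{I\in\B(P)}\|1_{I\cap H_P}u\|_1&\lesssim M\mu|R|,\label{orth1}\\
\sum_{\pi(P)=R}\ \sum_{I\in\B(P)}\|D_I(1_{G_P}u)\|_2^2&\lesssim M\Lambda^{2h}\mu^2|R|.\label{orth2}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $\pi(P)=R$, $z\in P$ and $\nu_P^*(z)\ge1$. Then the child of $R$ containing $z$ has its level in the window of $P$. Therefore
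\begin{equation}\label{overlap}
\sum_{\pi(P)=R}1_{\{\nu_P^*\ge1\}}\le3\kappa\,1_R .
\end{equation}
This gives \eqref{orth1}, since a block has $M$ levels.

For \eqref{orth2}, write $n_1=n(P)+3N$ and $D_P^*=1_P(\E_{n_1}-\E_{n(P)})$. For $I\in\B(P)$ we have $D_I=D_ID_P^*$, so $\sum_{I\in\B(P)}\|D_Iv\|_2^2\le M\|D_P^*v\|_2^2$ for every $v$. Let $\tilde u$ be obtained from $1_Ru$ by averaging over each child of $R$. Then $|\tilde u|\le\Lambda\mu$, and $\E_{n_1}u=\E_{n_1}\tilde u$ on the part of $P$ where $\nu_P^*=0$.

The set $G_P$ is a union of cubes of level $n_1$, and $|\E_{n_1}u|\le\Lambda^{h+1}\mu$ on it by \eqref{growth}. Thus, on $P$,
\[
\E_{n_1}(1_{G_P}u)=c\,\E_{n_1}\tilde u+r_P,\qquad|r_P|\le2\Lambda^{h+1}\mu\,1_{\{\nu_P^*\ge1\}},
\]
where $c=1$ if $0\in Z$ and $c=0$ otherwise. Orthogonality of martingale differences gives $\sum_P\|D_P^*\tilde u\|_2^2\le3\kappa\|\tilde u\|_2^2\lesssim\mu^2|R|$. By \eqref{overlap}, $\sum_P\|r_P\|_2^2\lesssim\Lambda^{2h}\mu^2|R|$. These two bounds prove \eqref{orth2}.
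\end{proof}

\section{Proof of the main results}\label{proofs}

\subsection{The lower bound}\label{lowsec}
We let the weight and its reciprocal concentrate at lattice points, and choose $\Omega$ positive near all rational directions.

\begin{proof}[Proof of Theorem \ref{lower}]
Let
\[
E=\bigcup_{v\in\Z^d\setminus\{0\}}\Big\{\theta\in S^{d-1}:\ \big|\theta-v/|v|\big|<c_0|v|^{-d-1}\Big\}.
\]
Since $(d+1)(d-1)>d$, we can choose $0<c_0\le1$ so that $E$ has normalized surface measure $\beta\le1/2$. Put $\Omega=1_E-\beta$. Then $\Omega$ has integral zero, $|\Omega|\le1$, and $\Omega\ge1/2$ on $E$.

Call $z\in\Z^d$ even or odd according to the parity of the sum of its coordinates. Let $\varepsilon=1/L$. On the cell $z+[-\frac12,\frac12)^d$, define
\[
w(x)=\begin{cases}|x-z|^{-d+\varepsilon},&z\text{ even},\\ L\,|x-z|^{d-\varepsilon},&z\text{ odd},\end{cases}\qquad\sigma=1/w .
\]
Every cell has $w$-measure comparable to $L$ and $\sigma$-measure comparable to $1$. Hence $\av{w}_I\av{\sigma}_I\lesssim L$ if $\operatorname{diam}I>1/8$. A smaller cube which meets a ball $B(z,1/4)$, $z\in\Z^d$, lies in one cell. The same bound then follows from the standard estimate $[\,|x|^{\pm(d-\varepsilon)}]_{A_2}\lesssim1/\varepsilon$. On a cube which avoids all these balls we have $1\lesssim w\lesssim L$. Altogether, $[w]_{A_2}\lesssim L$.

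Put $\rho=\frac{c_0}{8}2^{-(L+1)d}$, and note that $\rho^\varepsilon\approx1$. Let $X$ be the union of the balls $B(z,\rho)$ with $z$ even and $|z|\le2^L$. Let $Y$ be the corresponding union for odd $z$. Each ball of $X$ has $w$-measure comparable to $L$, and each ball of $Y$ has $\sigma$-measure comparable to $1$. So $f=\sigma1_Y$ and $g=w1_X$ satisfy
\[
\|f\|_{L^2_w}^2\approx2^{Ld},\qquad\|g\|_{L^2_\sigma}^2\approx L\,2^{Ld}.
\]
Let $x\in X$ and $y\in Y$ lie in the balls centred at $z$ and $z'$, and put $v=z-z'$. Then $1\le|v|\le2^{L+1}$, and
\[
\Big|\frac{x-y}{|x-y|}-\frac v{|v|}\Big|\le\frac{4\rho}{|v|}<c_0|v|^{-d-1}.
\]
Thus the kernel of $T_\Omega$ is $\gtrsim|v|^{-d}$ at $(x,y)$. Summing over the centres, we get
\begin{equation}\label{lowform}
\iint\frac{\Omega\big(\frac{x-y}{|x-y|}\big)}{|x-y|^d}f(y)g(x)\,dy\,dx\gtrsim L\sum_{z,z'}|z-z'|^{-d}\gtrsim L^2\,2^{Ld}.
\end{equation}
The last step holds because, for each even $z$ with $|z|\le2^{L-1}$, the sum over $z'$ is $\gtrsim L$.

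The supports of $f$ and $g$ are separated and the integrand is nonnegative. By monotone convergence, the left side of \eqref{lowform} is the limit of $\langle T_\Omega\min(f,j),\min(g,j)\rangle$ as $j\to\infty$. Dividing by the norms of $f$ and $g$ gives $\|T_\Omega\|_{L^2_w\to L^2_w}\gtrsim L^{3/2}$.
\end{proof}

\subsection{The upper bound}
The main step is an estimate for one layer.

\begin{prop}\label{onelayer}
For $M=1,2,4,\dots$, and with $\tau=2^{-\gamma M/4}$,
\[
\sum_I|\langle U_I^Mf,g\rangle|\lesssim\qq^{1/2}\aa\Big(\frac{\log(2M)}{\sqrt M}+\tau^{1/4}\sqrt{\log(2M)}\Big).
\]
\end{prop}

\begin{proof}
For $I\in\B(P)$, we split both $f$ and $g$ into their restrictions to $H_P$ and to $P\setminus H_P$. This produces four sums. The two mixed ones are symmetric, under the exchange of $(f,W,U_I)$ with $(g,W^{-1},U_I^*)$, so three cases remain. We shall use that, by \eqref{A2use} and the kernel bound in Lemma \ref{layer},
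\begin{equation}\label{trivial}
|\langle U_I(1_Ff),1_Gg\rangle|\lesssim\qq^{1/2}|I|\,\av{1_F|f_I|}_I\av{1_G|g_I|}_I
\end{equation}
for all measurable sets $F,G$.

\medskip\noindent\emph{Case 1: both functions are restricted to $P\setminus H_P$.}
Group the blocks according to $R=\pi(P)$ and pass to $R$-coordinates. By Lemma \ref{layer},
\[
|\langle U_Iu,v\rangle|\lesssim2^{-\delta N/2}\|D_Iu\|_2\|D_Iv\|_2 .
\]
Apply the Cauchy--Schwarz inequality, then \eqref{orth2} with $h=2M$, and then \eqref{sparse2}. The contribution is
\[
\lesssim M\Lambda^{4M}2^{-\delta\kappa M/2}\,\qq^{1/2}\aa\le M4^{-M}\qq^{1/2}\aa,
\]
where we used \eqref{c1}.

\medskip\noindent\emph{Case 2: both functions are restricted to $H_P$.}
Lemma \ref{decay} and Lemma \ref{count}(ii), with $k=M$, give
\[
\sum_P\sum_{I\in\B(P)}|I|\av{1_{H_P}|f_I|}_I^2\lesssim\aa\tau ,
\]
and likewise for $g$. By \eqref{trivial}, the contribution is $\lesssim\qq^{1/2}\aa\tau$.

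\medskip\noindent\emph{Case 3: $f$ is restricted to $H_P$, and $g$ to $P\setminus H_P$.}
We sort the points of $P\setminus H_P$ by their number of generations. Put $h_0=1+\log_2M$ and $h_j=2^jh_0$, and let $\ell$ be the least index with $h_\ell\ge2M$. Then $\ell\lesssim\log(2M)$ and $h_\ell\le4M$. The set $P\setminus H_P$ is partitioned by
\[
G_{P,0}=\{z\in P:\nu_P^*\le h_0\},\qquad G_{P,j}=\{z\in P:h_{j-1}<\nu_P^*\le\min(h_j,2M)\},
\]
where $1\le j\le\ell$. Put $s_j=c_1h_j$, so that $s_j\le N$.

Let $I\in\B(P)$ have level $n$. The function $\nu_P^n$ is constant on $I$. If its value exceeds $h_j$, then $I$ does not meet $G_{P,j}$, and the corresponding term vanishes. Otherwise $I\cap H_P$ is the disjoint union of
\[
F_{I,j}=\{z\in I\cap H_P:\ \nu_P^n\le h_j<\nu_P^{n+s_j}\},\qquad F'_{I,j}=\{z\in I\cap H_P:\ \nu_P^{n+s_j}\le h_j\}.
\]
Both sets are empty in the vanishing case. Since $\nu_P^t(z)$ is nondecreasing in $t$, it passes the value $h_j$ at most once. It follows that
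\begin{equation}\label{mult}
\sum_{I\in\B(P)}1_{F_{I,j}}\le s_j .
\end{equation}
We must estimate the pairings of $U_I(1_{F'_{I,j}}f)$ and of $U_I(1_{F_{I,j}}f)$ with $1_{G_{P,j}}g$.

\smallskip\noindent\emph{(a) The sets $F'_{I,j}$.}
Let $R=\pi(P)$ and use $R$-coordinates. By \eqref{growth}, we have $\E_{n+s_j}|1_{F'_{I,j}}f^i|\le\Lambda^{h_j+1}\av{|f^i|}_R$. Hence \eqref{Uest} and \eqref{orth1} give
\[
\sum_{\pi(P)=R}\ \sum_{I\in\B(P)}\|U_I(1_{F'_{I,j}}f^i)\|_2^2\lesssim2^{-\delta s_j}\Lambda^{h_j}M\av{|f^i|}_R^2\,|R| .
\]
Because $U_I=D_IU_I$, we may pair these functions with $D_I(1_{G_{P,j}}g^i)$ and apply \eqref{orth2} with $h=h_j$. Summing over $R$ by \eqref{sparse2}, and using \eqref{c1}, we obtain a total of
\[
\lesssim\qq^{1/2}\aa\sum_{j=0}^{\ell}M\,2^{-\delta s_j/2}\Lambda^{3h_j/2}\le\qq^{1/2}\aa\sum_{j=0}^{\ell}M4^{-h_j}\lesssim\frac{\qq^{1/2}\aa}{M}.
\]

\smallskip\noindent\emph{(b) The sets $F_{I,j}$ with $j\ge1$.}
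By \eqref{trivial}, these terms contribute $\lesssim\qq^{1/2}\sum_{j\ge1}(X_jY_j)^{1/2}$, where
\[
X_j=\sum_P\sum_{I\in\B(P)}|I|\av{1_{F_{I,j}}|f_I|}_I^2,\qquad Y_j=\sum_P\sum_{I\in\B(P)}|I|\av{1_{G_{P,j}}|g_I|}_I^2 .
\]
Lemma \ref{decay}, Lemma \ref{count}(ii) and \eqref{mult} give $X_j\lesssim h_j\aa\tau/M$. On the other hand, $\sum_{j\ge1}h_j1_{G_{P,j}}\le2\nu_P^*$. So Lemma \ref{decay} and Lemma \ref{count}(i) give $\sum_{j\ge1}h_jY_j\lesssim M(\aa+M)$. The factors $h_j$ and $M$ cancel between these two estimates, and the Cauchy--Schwarz inequality yields
\[
\sum_{j=1}^\ell(X_jY_j)^{1/2}\lesssim\Big(\frac{\aa\tau}{M}\Big)^{1/2}\ell^{1/2}\big(M(\aa+M)\big)^{1/2}\lesssim\aa\,\tau^{1/4}\sqrt{\log(2M)} .
\]

\smallskip\noindent\emph{(c) The sets $F_{I,0}$.}
This time we group the cubes according to $R=\pi(I)$. The kernel bound, \eqref{coord} and \eqref{growth} give
\[
|\langle U_I(1_{F_{I,0}}f),1_{G_{P,0}}g\rangle|\lesssim\sum_i\av{|g^i|}_I\int_{F_{I,0}}|f^i|\lesssim\qq^{1/2}\av{|g_R|}_R\int_{F_{I,0}}|f_R| .
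\]
Put $\chi_R=\sum_{\pi(I)=R}1_{F_{I,0}}$. If $z\in F_{I,0}$ and $\pi(I)=R$, then the child of $R$ containing $z$ has its level in $(n(I),n(I)+s_0]$. Hence $\chi_R\le s_0$. Also $\nu_R=\nu_I$ on $I$ when $\pi(I)=R$. By Lemma \ref{decay}, Lemma \ref{count}(ii) and \eqref{mult},
\[
\sum_{R\in\Sp}|R|\av{\chi_R|f_R|}_R^2\lesssim s_0\int\varphi^2\sum_I1_{F_{I,0}}2^{-\gamma\nu_I}\lesssim\frac{s_0^2\,\aa}{M}.
\]
Together with \eqref{sparse1}, this bounds the contribution by a constant times $\qq^{1/2}\aa\,s_0/\sqrt M$. Since $s_0\lesssim\log(2M)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Sum Proposition \ref{onelayer} over $M=2^r$, $r\ge0$. The first term gives a convergent series. As $\gamma\approx1/\aa$, the second gives
\[
\sum_{r\ge0}\sqrt{r+1}\ 2^{-\gamma2^r/16}\lesssim\log^{3/2}(e+\aa).
\]
Therefore $|\sum_I\langle T_If,g\rangle|\lesssim\qq^{1/2}\aa\log^{3/2}(e+\aa)$, uniformly in $\omega$ and $n_{\max}$. We insert this into \eqref{repr} and use \eqref{NPTV} for the smooth part. The theorem follows by duality between $L^2_W$ and $L^2_{W^{-1}}$.
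\end{proof}

\section{Commutators of rough singular integrals}\label{commsec}

We use the conjugation method of Coifman, Rochberg and Weiss \cite{CRW76}, in the quantitative form of \cite{CPP12}.

\begin{proof}[Proof of Theorem \ref{comm}]
Assume $\|\Omega\|_\infty\le1$ and $\|b\|_{BMO}\le1$, and suppose first that $b$ is bounded. Let $t$ be real with $|t|\le c/\aa$, where $c=c(d)$ is small. H\"older's inequality, \eqref{RH} and the John--Nirenberg inequality give
\[
\av{e^{t(b-\av{b}_I)}w_e}_I\lesssim\av{w_e}_I
\]
for every cube $I$ and every vector $e$. The same holds for $W^{-1}$. As inequalities between positive matrices, these read
\[
\av{e^{tb}W}_I\le Ce^{t\av{b}_I}\av{W}_I,\qquad\av{e^{-tb}W^{-1}}_I\le Ce^{-t\av{b}_I}\av{W^{-1}}_I .
\]
The quantity $\|A^{1/2}B^{1/2}\|$ is increasing in each of the positive matrices $A,B$. Hence $[e^{tb}W]_{A_2}\lesssim\qq$.

The norm of $e^{\zeta b}T_\Omega e^{-\zeta b}$ on $L^2_W$ equals the norm of $T_\Omega$ for the weight $e^{tb}W$, with $t=2\operatorname{Re}\zeta$. By Theorem \ref{upper}, it is $\lesssim\qq^{3/2}\log^{3/2}(e+\qq)$ for $|\zeta|\le c/(2\aa)$. The $k$th derivative of this entire function at $\zeta=0$ is $T_\Omega^{b,k}$. Cauchy's estimate and $\aa\lesssim\qq$ give the upper bound.

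For general $b$, apply this to the truncations $b_j=\max(-j,\min(b,j))$, whose $BMO$-norms are uniformly bounded. For bounded compactly supported $f$, the functions $T_\Omega^{b_j,k}f$ converge to $T_\Omega^{b,k}f$ locally in measure, and Fatou's lemma applies.

For sharpness, take $\Omega,w,f,g,X,Y$ as in Subsection \ref{lowsec}. Let $b(x)$ be the logarithm of the distance from $x$ to the set of even lattice points. This function belongs to $BMO$ and does not depend on $L$. We have $b\le\log\rho$ on $X$ and $|b|\le1$ on $Y$, so $b(y)-b(x)\ge L$ for $x\in X$ and $y\in Y$. The kernel of $T_\Omega^{b,k}$ is that of $T_\Omega$ multiplied by $(b(x)-b(y))^k$. On $X\times Y$, this factor has constant sign and modulus at least $L^k$. The argument following \eqref{lowform} now gives $\|T_\Omega^{b,k}\|_{L^2_w\to L^2_w}\gtrsim L^{k+3/2}$, while $[w]_{A_2}\lesssim L$.
\end{proof}

\end{document}
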